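\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ci}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\hh}{\mathfrak h}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\Lo}{\mathcal L_0}
\newcommand{\hA}{\widehat A}
\newcommand{\hV}{\widehat V}
\newcommand{\hb}{\widehat{\mathsf b}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\mean}[1]{\langle #1\rangle}

\title{The quasiparticle lifetime of weakly interacting\\ lattice fermions in one dimension}
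\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider spinless fermions on $\Z$ at half filling, with nearest neighbour hopping and a finite range pair potential of strength $\lambda$. At positive temperature, the golden rule integral for the decay rate of a quasiparticle diverges. We prove that the equilibrium Green function decays exponentially on the time scale $1/(\lambda^2\ln\lambda^{-1})$, with an explicit rate, in the limit $\lambda\to0$. The result holds at every positive temperature, uniformly in the momentum, and for all rescaled times. It confirms for these chains a prediction of Young, Lloyd and von Keyserlingk. Integrable and non-integrable interactions are both covered, and no closure assumption is made.
\end{abstract}

\tableofcontents

\section{Introduction}

Kinetic theory predicts that an interaction of strength $\lambda\ll1$ gives quasiparticles a lifetime of order $\lambda^{-2}$. Lukkarinen and Spohn proved this for equilibrium time correlations of the discrete nonlinear Schr\"odinger equation \cite{LS11}, and predicted the same law for lattice fermions \cite{LS09}. The fermionic statement was recently proved by Madsen, Nam, Spohn and Tran \cite{MNST}. Both theorems concern dimensions $d\ge4$ and short kinetic times. Out of equilibrium, Deng and Hani derived the wave kinetic equation for $d\ge3$ \cite{DH}. In one dimension, the corresponding expansions have reached only the power $2/3$ of the kinetic time; see \cite{VW} and the references there.

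In one dimension the prediction itself breaks down. Two particles with almost equal velocities stay together for a long time, and the golden rule integral diverges at every positive temperature. Young, Lloyd and von Keyserlingk \cite{YLK} singled out the dependence of the lifetime on the interaction strength as an open question for fermion chains. Using numerics and non-rigorous resummations, they predicted a decay rate of order $\lambda^2\ln\lambda^{-2}$. A related broadening by near resonances had been studied formally for oscillator chains in \cite{GLC}. To our knowledge, the logarithmic law has not been proved for any interacting fermion chain.

Our starting point is an idea of Lukkarinen, Pirnes and Vuoksenmaa \cite{LPV}, who study the truncated cumulant hierarchy in $d\ge3$. They freeze the momentum transferred in a collision and treat the oscillatory integral over the remaining pair of momenta as a separate object, the collision control map. For nearest neighbour hopping, a summation rule turns the phase of this integral into a single cosine. The pair integral can thus be controlled first and the transfer integrated afterwards, which lets them remove the memory from the collision operator. We apply this reduction to the full, untruncated hierarchy in $d=1$. Here it shows that the dissipative part of a repeated collision loses exactly one logarithm, while the part which depends on the order of the two collisions loses none.

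Our main result proves the predicted law for half filled chains, with its constant and its exponential profile.

\subsection{The microscopic system and its golden rule}

Let $\T=\R/2\pi\Z$. Integrals over $\T$ use the normalized measure, and $|k|$ is the distance from $k$ to $2\pi\Z$. Let $V:\Z\to\R$ be even and finitely supported, with $V(0)=0$, and set $\hV(k)=\sum_x\e^{-\ci kx}V(x)$. With fermionic operators $a_x$ and $n_x=a_x^*a_x$, the Hamiltonian is
\begin{equation}\label{eq:H}
H=-\frac12\sum_x(a_x^*a_{x+1}+a_{x+1}^*a_x)+\frac\lambda2\sum_{x,y}V(x-y)\Big(n_x-\frac12\Big)\Big(n_y-\frac12\Big).
\end{equation}
It generates a dynamics $X\mapsto X(t)$ on the infinite lattice \cite{BR}. Fix an inverse temperature $\beta\in[0,\infty)$. For small $\lambda>0$, let $\rho$ be the infinite volume limit of the periodic Gibbs states of \eqref{eq:H}. It is stationary, and invariant under translations and gauge transformations. The Green function is
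\[
G_\lambda(p,t)=\sum_x\e^{-\ci px}\rho\big(a_x(t)a_0^*+a_0^*a_x(t)\big).
\]
By the Lieb--Robinson bound, the sum converges absolutely. The Fermi function and the Hartree--Fock dispersion relation are
\begin{equation}\label{eq:HF}
W(p)=\frac1{1+\e^{-\beta\cos p}},\qquad
\varepsilon_\lambda(p)=-\cos p-\lambda\int\dd p'\,\hV(p-p')\Big(W(p')-\frac12\Big).
\end{equation}

Up to positive Fermi factors in the integrand, the golden rule rate is $\lambda^2$ times
\[
\int\dd p_2\dd p_3\,\big(\hV(p-p_2)-\hV(p-p_3)\big)^2\,\delta\big(\cos p+\cos(p_2+p_3-p)-\cos p_2-\cos p_3\big).
\]
The argument of the $\delta$-function has a saddle point at $(p_2,p_3)=(p,\pi-p)$, where the two fermions have the same velocity. This causes a logarithmic divergence.

\section{Main results}

We use throughout the notation
\[
\Lambda=\ln\lambda^{-1},\qquad T=\frac1{\lambda^2\Lambda},\qquad
\Gamma(p)=\frac{\big(\hV(0)-\hV(\pi-2p)\big)^2}{\pi|\cos p|}\,W(p)\big(1-W(p)\big).
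\]
The function $\Gamma$ extends continuously, with the value zero, to $p=\pm\pi/2$.

\begin{theorem}[Exponential decay]\label{thm:main}
Let $V$ be as above and $0\le\beta<\infty$. For every $\tau_0<\infty$,
\[
\lim_{\lambda\to0}\ \sup_{|\tau|\le\tau_0}\ \sup_{p\in\T}\ \Big|\e^{\ci\varepsilon_\lambda(p)\tau T}G_\lambda(p,\tau T)-\e^{-\Gamma(p)|\tau|}\Big|=0 .
\]
\end{theorem}

The spectral function is the probability measure $\mu_{\lambda,p}$ with $G_\lambda(p,t)=\int\e^{-\ci Et}\mu_{\lambda,p}(\dd E)$.

\begin{corollary}[Line shape]\label{cor:main}
Suppose $\Gamma(p)>0$. Under $\mu_{\lambda,p}$, the variable $T(E-\varepsilon_\lambda(p))$ converges in law to the Lorentzian of half width $\Gamma(p)$. Moreover, $\int_0^{s_0}|G_\lambda(p,s\lambda^{-2})|^2\dd s\to0$ for every $s_0>0$.
\end{corollary}

Thus the decay law on the kinetic scale, proved in \cite{MNST} for $d\ge4$, fails for $d=1$. For the XXZ chain, where $V(x)=\ind(|x|=1)$, the rate is
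\[
\Gamma(p)=\frac{4|\cos p|^3}{\pi\cosh^2(\frac\beta2\cos p)}.
\]

\begin{remark}
The constant $\Gamma$ is the one suggested by cutting off the golden rule at the kinetic time. The prediction in \cite{YLK} extends to many other systems, and we do not treat spin, other hoppings or other fillings. Half filling is essential in our proof: it makes the kernel $\mathsf b_0$ of Proposition \ref{prop:hier} vanish on pairs which do not disperse. Where $\Gamma(p)=0$, the theorem says only that there is no decay on the scale $T$.
\end{remark}

\subsection{Definitions of spaces and norms}

We measure momenta from the Fermi point. Set $\xi_{x,+}=\ci^xa_x^*$, $\xi_{x,-}=\ci^{-x}a_x$, and $\xi_\sigma(k)=\sum_x\e^{\ci kx}\xi_{x,\sigma}$. Both flavours $\sigma=\pm$ then have the same frequency and the same free covariance,
\begin{equation}\label{eq:omega}
\omega(k)=\varepsilon_\lambda(k+\tfrac\pi2)=\sin k+\lambda\sum_{r\text{ odd}}t_r\sin rk,\qquad \nu(k)=\frac1{1+\e^{-\beta\sin k}} .
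\end{equation}
The sum is finite, and the $t_r$ do not depend on $\lambda$. We also define the even functions
\[
g(k)=\big(\hV(0)-\hV(2k)\big)\sqrt{\nu(k)\nu(-k)},\qquad \gamma(k)=\frac{g(k)^2}{\pi|\sin k|}=\Gamma(k+\tfrac\pi2).
\]
For a triple of momenta, let
\[
\Omega=\omega(k_1)+\omega(k_2)+\omega(k_3)-\omega(k_1+k_2+k_3),\qquad m^2=\sum_{i<j}\sin^2\frac{k_i+k_j}2 .
\]

Let $\hh=L^2(\T;\C^2)$, with generalized basis $e_\sigma(k)$. Let $\F$ be the antisymmetric Fock space over $\hh$, and $\N$ its number operator. Vectors of $\F$ will represent observables, so from now on a ``particle'' is one field in a Wick polynomial. The operator $\Lo$ multiplies by $\ci\sum_j\omega(k_j)$. For $n\ge1$, $\F_n$ is the subspace $\N\le n$, and $\norm{\cdot}_n$ is the norm of an operator restricted to $\F_n$.

The symbol $c_n$ denotes a bound $Cn^C$, where $C$ depends only on $V$ and $\beta$ and may change between occurrences. An operator $\mathsf b:\hh^{\otimes j}\to\hh^{\otimes j'}$ with $j,j'\le4$ defines a normal ordered monomial on $\F$. On $n$ particles this is $\mathsf b\otimes1$, followed by antisymmetrization and multiplied by a number at most $c_n$. Bounds for kernels therefore pass to $\F_n$ at the cost $c_n$.

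We use the Schur test in the following form. If a kernel is bounded by $f_1f_2$, its squared norm is at most $\sup_{\rm in}\int_{\rm out}f_1^2\cdot\sup_{\rm out}\int_{\rm in}f_2^2$. Finally, $\mean y=\sqrt{1+y^2}$, and $o(1)$ refers to $\lambda\to0$ with particle numbers and rescaled times fixed.

\subsection{Structure and key ideas of the proof}

Section \ref{sec:prel} writes the exact dynamics in terms of Wick polynomials, in the spirit of \cite{LM,LP}, and records the summation rule. In Section \ref{sec:control} we bound the first two terms of the Dyson series. We then show that they approximate the dynamics over a time $\delta T$ with error $O(\delta^{3/2})$. This step adapts a doubling argument from rough path theory \cite{Da,BG}, and it removes the need to estimate Feynman diagrams of higher order.

Section \ref{sec:phase} identifies the leading logarithm. A particle moves along a straight line and emits pairs whose relative velocity is logarithmically uniform between $\lambda$ and $1$. Section \ref{sec:states} draws two consequences. First, emitted pairs are not absorbed at later times. Second, $n$ particles emit at a rate $O(n)$, although coherent emission could a priori give $n^2$ and lead to an explosion. The reason is an approximate $U(2)$ symmetry, and the mechanism is the one known as colour coherence in the theory of jets \cite{BCM}. These facts allow us to iterate the short time approximation in Section \ref{sec:proofs}.

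\section{Preliminaries}\label{sec:prel}

Let $\mathcal H$ be the Hilbert space of observables with scalar product $\rho(X^*X')$, and let $U_tX=X(t)$ be the unitary dynamics on it. The next proposition is proved in Appendix \ref{app:hier}.

\begin{proposition}\label{prop:hier}
For small $\lambda$ there are linear maps $S:\F_n\to\mathcal H$ and $B,\mathcal R:\F_n\to\F_{n+2}$, consistent in $n$, with the following properties.
\begin{enumerate}
\item[(a)] $\frac{\dd}{\dd t}U_tS=U_tS(\Lo+\lambda B+\lambda^2\mathcal R)$, and $Se_\sigma(k)=\nu(k)^{-1/2}\xi_\sigma(k)$.
\item[(b)] $\norm{\mathcal R}_n\le(Cn)^{Cn}$, and $|\mean{S\Phi,S\Psi}-\mean{\Phi,\Psi}|\le\lambda(Cn)^{Cn}\norm\Phi\norm\Psi$ on $\F_n$.
\item[(c)] $B=B_++B_0+B_-$, where the three monomials turn one particle into three, two into two, and three into one. Their kernels $\mathsf b_+,\mathsf b_0,\mathsf b_-$ conserve momentum, are smooth, and do not depend on $\lambda$. We have $|\mathsf b_\pm|\le Cm^2$, with $m$ evaluated at the created or annihilated triple. The kernel $\mathsf b_0$ vanishes when the pair has total momentum zero.
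\item[(d)] With $k_3=k-k_1-k_2$,
\begin{align*}
B_+e_\sigma(k)&=\frac\ci2\int\dd k_1\dd k_2\,w\;e_\sigma(k_1)\wedge e_\sigma(k_2)\wedge e_{-\sigma}(k_3),\\
w&=\big(\hV(k_2+k_3)-\hV(k_1+k_3)\big)\sqrt{\nu(k_1)\nu(k_2)\nu(k_3)/\nu(k)} .
\end{align*}
\end{enumerate}
\end{proposition}

The identity $\sin a+\sin b+\sin c-\sin(a+b+c)=4\sin\frac{a+b}2\sin\frac{a+c}2\sin\frac{b+c}2$, applied to each harmonic in \eqref{eq:omega}, gives
\begin{equation}\label{eq:product}
\Omega=4\big(1+O(\lambda)\big)\prod_{i<j}\sin\frac{k_i+k_j}2 .
\end{equation}
Let $E_P(p)=\omega(p)+\omega(P-p)$ be the energy of a pair with total momentum $P$. The following is the summation rule of \cite{LPV}, extended to include the Hartree--Fock correction.

\begin{lemma}\label{lem:sum}
Let $P=2u$ and $R=2\omega(u)$, so that $|R|\asymp|P|$. For smooth $f$ on $\T$ there is a smooth $F$ on $[-1,1]$ such that, for all bounded $\Phi$,
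\[
\int\dd p\,f(p)\Phi(E_P(p))=\int_{-1}^1\frac{F(y)\Phi(Ry)}{\pi\sqrt{1-y^2}}\,\dd y .
\]
We have $|F(1)|\le2|f(u)|$ and $|F(-1)|\le2|f(u+\pi)|$. Both $F$ and $E_P/R$ depend smoothly on $u$ and on any smooth parameters of $f$, uniformly in small $\lambda$.
\end{lemma}
\begin{proof}
Since $\sin r(u+\phi)+\sin r(u-\phi)=2\sin ru\cos r\phi$, we have $E_P(u+\phi)=R\,Q_u(\cos\phi)$. Here $Q_u(y)=y+O(\lambda)$ is an odd polynomial with smooth coefficients and $Q_u(1)=1$. Hence $1-Q_u(y)^2$ equals $1-y^2$ times a smooth factor $1+O(\lambda)$. The even part of $\phi\mapsto f(u+\phi)$ is a smooth function of $\cos\phi$. Now substitute $y=Q_u(\cos\phi)$.
\end{proof}

The rule yields the following densities of states, proved in Appendix \ref{app:dos}.

\begin{lemma}\label{lem:dos}
Uniformly in $E\in\R$, $P,K\in\T$ and $\eta\ge\lambda^3$, with $k_3=K-k_1-k_2$,
\begin{align}
\int\dd p\,\ind(|E_P(p)-E|\le\eta)&\le C(\eta/|P|)^{1/2},\label{eq:dos2}\\
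\int\dd k_1\dd k_2\,m^2\,\ind(|\Omega-E|\le\eta)&\le C\eta\Lambda .\label{eq:dos3}
\end{align}
\end{lemma}

We also need a finite time version of Kato's smoothing estimate \cite{Ka}.

\begin{lemma}\label{lem:kato}
Let $H_0$ be self-adjoint and $\norm{X\ind(|H_0-E|\le1/h)}^2\le D/h$ for all $E$. Then $\int_I\norm{X\e^{\ci sH_0}\psi}^2\dd s\le CD\norm\psi^2$ for every interval $I$ of length $h$.
\end{lemma}
\begin{proof}
Majorize $\ind_I$ by a nonnegative function with integral $Ch$ and Fourier support in $[-1/h,1/h]$. Split $\psi$ into spectral windows of length $1/h$. Only equal or neighbouring windows contribute to the integral.
\end{proof}

\section{Collision control}\label{sec:control}

Let $B(s)=\e^{-s\Lo}B\e^{s\Lo}$. For an interval $I$, define $\chi_I(y)=\int_I\e^{-\ci sy}\dd s$ and
\begin{gather*}
A_I=\lambda\int_IB(s)\,\dd s=A_I^++A_I^0+A_I^-,\qquad
Z_I=\lambda^2\iint_{I^2}\operatorname{sgn}(s_2-s_1)B(s_2)B(s_1)\,\dd s_1\dd s_2,\\
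Y_I=1+A_I+\tfrac12\big((A_I)^2+Z_I\big).
\end{gather*}
Thus $Y_I$ is the Dyson series up to second order. If $I'$ immediately follows $I$, then
\begin{equation}\label{eq:chen}
Z_{I\cup I'}=Z_I+Z_{I'}+[A_{I'},A_I].
\end{equation}
Normal ordering of $B_-(s_2)B_+(s_1)$ produces terms with $j=0,1,2,3$ contractions. We denote their contributions to $Z_I$ by $Z_I^{(j)}$.

\subsection{Estimates for two collisions}

\begin{lemma}\label{lem:pair}
If $|I|=h$, then $\norm{Z_I^{(2)}}_n+\norm{Z_I^{(3)}}_n\le c_n\lambda^2h$.
\end{lemma}
\begin{proof}
We may assume $h\ge1$. For $j=2$, the incoming momenta $(k,l)$ become $(k-P,k')$, with $k'=l+P$ and $P\in(-\pi,\pi]$. The contracted pair has momenta $(p,P-p)$. Let $f(p)$ be the product of the two vertex kernels for a choice of flavours, and set $x=E_P(k)$, $x'=E_P(k')$. Up to a factor $C\lambda^2$, the kernel is
\[
\int\dd p\,f(p)\iint_{I^2}\operatorname{sgn}(s_2-s_1)\,\e^{\ci s_2(E_P(p)-x')-\ci s_1(E_P(p)-x)}\,\dd s_1\dd s_2 .
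\]
It is $O(h^2)$, so the region $|P|\le1/h$ contributes $O(h)$ to the norm. For the other $P$, use Lemma \ref{lem:sum} and the Fourier transform of the sign function to write the kernel as
\begin{equation}\label{eq:pairkernel}
\frac1{\ci\pi R}\int_\R\mathsf F(E/R)\,\chi_I(E-x)\overline{\chi_I(E-x')}\,\dd E,\qquad
\mathsf F(y)={\rm p.v.}\!\int_{-1}^1\frac{F(y')\,\dd y'}{\pi(y-y')\sqrt{1-y'^2}} .
\end{equation}
For $F=1$, the function $\mathsf F$ vanishes on $(-1,1)$ and has modulus $(y^2-1)^{-1/2}$ outside. For general $F$, subtract $F(y)$ from the numerator if $|y|<1$, and $F(\pm1)$ if $\pm y>1$. This shows that the restriction of $\mathsf F$ to $(-1,1)$ extends smoothly to $[-1,1]$, and that
\[
|\mathsf F(y)-\mathsf F(x/R)|\le C\min(1,|y-x/R|)+\sum_\pm\frac{|F(\pm1)|\,\ind(\pm y>1)}{|y\mp1|^{1/2}} .
\]
We estimate the three resulting parts of \eqref{eq:pairkernel}.

The constant $\mathsf F(x/R)$ gives $-2\ci R^{-1}\mathsf F(x/R)\int_I\e^{\ci s(x-x')}\dd s$. The exponential is a conjugation by the free evolution. By smoothness, $R^{-1}\mathsf F(x/R)=\Xi(k,l)/P+O(1)$ with bounded $\Xi$. Truncated Hilbert transforms are uniformly bounded on $L^2$, so this part has norm $O(h)$.

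By Cauchy--Schwarz in $E$, the minimum contributes at most $Ch^{1/2}|P|^{-3/2}$. Its integral over $|P|>1/h$ is $O(h)$.

The two edge terms correspond to the two solutions $u\in\T$ of $2u=P$. At such an edge,
\[
|F|\le C\,m(u,u,k-2u)^2\,m(u,u,k'-2u)^2 .
\]
Put $a=|\sin u|$ and $a'=|\sin\frac{k-u}2|$. Then $m(u,u,k-2u)^2=a^2+2a'^2$. By \eqref{eq:product}, the distance from $x$ to the edge $2\omega(u)$ is comparable to $aa'^2$. Cauchy--Schwarz bounds the edge term by $C\sqrt{M(k,u)M(k',u)}$, where
\[
M(k,u)=\frac{a^4+a'^4}{a^{1/2}}\int_0^\infty\frac{y^{-1/2}\,\dd y}{(y+aa'^2+1/h)^2}\le\frac C{(a'^2+1/h)^{3/2}}+\frac C{a^2}.
\]
The integral of $M$ over $|P|>1/h$ is $O(h)$, and the Schur test applies.

For $j=3$ the operator is a Fourier multiplier, obtained by setting $k'=k$ and integrating the same kernel over $P$. The same bounds apply, and the term $\Xi/P$ integrates to zero.
\end{proof}

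\begin{proposition}\label{prop:two}
Let $|I|=h\le\lambda^{-3}$ and $\delta=h/T$. Then
\begin{equation}\label{eq:Abound}
\norm{A_I^\pm}_n\le c_n\delta^{1/2},\qquad \norm{A_I^0}_n\le c_n\lambda h^{1/2},\qquad \norm{A_I+A_I^*}_n=O_n(\lambda+\lambda^2h).
\end{equation}
If $J$ runs over the partition of $I$ into $2^r$ equal intervals, $r\ge0$, then
\begin{equation}\label{eq:Zbound}
\Big\Vert\sum_JZ_J\Big\Vert_n\le c_n(2^{-r/4}\delta+\lambda^2h).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:dos3}, Lemma \ref{lem:kato} applies to $X=\mathsf b_-$ and $X=\mathsf b_+^*$ with $D=C\Lambda$. Expand $\mathsf b_0$ in Fourier series in one incoming and one outgoing momentum. As $\mathsf b_0$ vanishes at $P=0$, each flavour component becomes $\sum_{j,j'}X_j^*f_{jj'}(P)X_{j'}$, where $\sum\norm{f_{jj'}}_\infty<\infty$ and
\[
(X_j\psi)(P)=|P|^{1/2}\int\dd p\,\e^{\ci jp}\psi(p,P-p).
\]
By \eqref{eq:dos2}, Lemma \ref{lem:kato} applies to $X_j$ with $D=Ch^{1/2}$. For disjoint intervals $J\subset I$ of length $\ell$ and a unit vector $\Psi\in\F_n$, we obtain
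\begin{equation}\label{eq:square}
\sum_J\norm{A_J^+\Psi}^2\le c_n\frac hT,\qquad \sum_J\norm{A_J^-\Psi}^2\le c_n\frac\ell T,\qquad \sum_J\norm{A_J^0\Psi}^2\le c_n\lambda^2\sqrt{\ell h}.
\end{equation}
Indeed, the second bound follows from Cauchy--Schwarz on each $J$ and smoothing on $I$. The same argument for $\mathsf b_+^*$ and a single $J$ gives the first by duality. For the third, use the dual smoothing estimate for $X_j^*$ on each $J$, and then smoothing for $X_{j'}$ on $I$. The adjoints obey the same bounds with $+$ and $-$ exchanged. This proves the first two claims of \eqref{eq:Abound}.

For the third claim, write $S^*S=1+\lambda X$ as a form on $\F_{n+4}$, with $X=O_n(1)$. Unitarity of $U_t$ gives $\lambda(B+B^*)=-\lambda[X,\Lo]+O_n(\lambda^2)$ as a form on $\F_{n+2}$. Integrate this identity along the free evolution.

By \eqref{eq:chen}, $\sum_JZ_J$ is a sum over the dyadic lengths $\ell<2^{-r}h$ of expressions $\sum[A_{J''},A_{J'}]$. Here $J',J''$ are the two halves of a dyadic interval of length $2\ell$. The terms with $j=2,3$ are covered, in total, by Lemma \ref{lem:pair}. It remains to bound the other terms on the level $\ell$ by $c_n(\ell/h)^{1/4}\delta$, for either order of $J'$ and $J''$.

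For all products except $A^-A^+$, move the left factor to the other side of the scalar product and use Cauchy--Schwarz with \eqref{eq:square}. The term $j=0$ of $A^-A^+$ is treated in the same way, because its two kernels act on different particles and can be interchanged.

For $j=1$, the incoming triple is $(k_1,k_2,k_3)$ and the outgoing one is $(k_1',k_2',k_3')$. The collisions are $k_1\to(p,k_2',k_3')$ and $(p,k_2,k_3)\to k_1'$. Denote their values of $m$ and $\Omega$ by $m_\pm$ and $\Omega_\pm$. At fixed total momentum, the kernel is at most
\[
C\lambda^2\ell^2\,\frac{m_+}{\mean{\ell\Omega_+}}\,\frac{m_-}{\mean{\ell\Omega_-}}\,\mathsf D(\Omega_+-\Omega_-),\qquad \mathsf D(y)=\min\Big(\frac h\ell,\frac1{|\sin\ell y|}\Big),
\]
where $\mathsf D$ bounds the geometric sum over the intervals. By \eqref{eq:dos3}, the squared first fraction has integral $O(\Lambda/\ell)$ over the outgoing triple. The same holds for the second fraction and the incoming triple.

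Let $L=(h/\ell)^{1/2}$. Restricting one of these integrals to $\ell|\Omega_\pm|>L$ gains a factor $1/L$. Hence that part of the kernel has norm at most $C\lambda^2h\Lambda L^{-1/2}$.

On the remaining part, $\Omega_+-\Omega_-=\Omega_{\rm out}-\Omega_{\rm in}$ has modulus at most $2L/\ell$. Momentum conservation gives $m_\pm\le C(m_{\rm in}+m_{\rm out})$; for instance, $p+k_2'=(k_1'+k_2')-(k_2+k_3)$. Where $m_{\rm in}\ge m_{\rm out}$, apply the Schur test with $f_1=m_+/\mean{\ell\Omega_+}$ and $f_2=m_{\rm in}\mathsf D$. By \eqref{eq:dos3} with $\eta=1/h$, we have $\int_{\rm in}f_2^2\le C\Lambda Lh/\ell^2$ on this part. The norm is thus at most $C\lambda^2\Lambda\sqrt{Lh\ell}$. The case $m_{\rm in}<m_{\rm out}$ is symmetric. Both bounds equal $C(\ell/h)^{1/4}\delta$.
\end{proof}

\subsection{Time evolution over a short interval}

\begin{proposition}\label{prop:sew}
Let $r_n(h)=\norm{U_hS-S\e^{h\Lo}Y_{[0,h]}}_n$. For each $n$, uniformly in $0\le\delta\le1$,
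\[
r_n(\delta T)\le c_n\delta^{3/2}+o(1).
\]
\end{proposition}
\begin{proof}
Write $\delta=h/T$, so that $\lambda^2h=\delta/\Lambda$. Take $K_n=(Cn)^{Cn}$ with $C$ large, and put $s_n=1+K_{n+4}/\Lambda$. Then $\norm S_{n+8}\le s_n$ and $s_{n+4}\le c_ns_n$. Proposition \ref{prop:two} gives the trivial bound $r_n(h)\le c_ns_n$ for $h\le T$. Differentiating $U_{h-s}S\e^{s\Lo}Y_{[0,s]}$ in $s$ gives
\[
r_n(h)\le K_n\lambda^2h+c_ns_n\lambda^3h^3,\qquad h\le1.
\]
If $\mathcal E_h$ denotes the difference which defines $r_n(h)$, then
\[
\mathcal E_{2h}=U_h\mathcal E_h+\mathcal E_h\e^{h\Lo}Y_{[0,h]}+S\e^{2h\Lo}\big(Y_{[h,2h]}Y_{[0,h]}-Y_{[0,2h]}\big).
\]
By \eqref{eq:chen}, the last bracket contains only terms of third and fourth order. Since $U_h$ and $\e^{h\Lo}$ are unitary,
\begin{equation}\label{eq:double}
r_n(2h)\le2r_n(h)+c_n\delta^{1/2}r_{n+4}(h)+c_ns_n\delta^{3/2}.
\end{equation}

We claim that, for suitable constants $a$ and $C_1$,
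\[
r_n(h)\le K_n\lambda^2h+C_1n^as_n\delta^{3/2}\qquad\text{for all $n$ and all } h\le T.
\]
This holds for $h\le1$. If it holds at $h\le T/2$, then \eqref{eq:double} gives
\[
r_n(2h)\le2K_n\lambda^2h+s_n\delta^{3/2}\big(C_1n^a(2+5^ac_n\delta^{1/2})+c_n\big).
\]
Fix one $c_n\ge1$ which works in all the above bounds. Choose $a$, and then $C_1$, so that $C_1n^a\ge c_n(5^{a+1}c_n)^3$ for all $n$. If $5^ac_n\delta^{1/2}\le1/5$, the bracket is less than $2^{3/2}C_1n^a$, and the claim holds at $2h$. Otherwise it follows at $2h$ from the trivial bound. The claim implies the proposition, since $s_n\to1$ and $\lambda^2T\to0$.
\end{proof}

\section{Estimates in phase space}\label{sec:phase}

From now on we fix $\tau>0$. All intervals have the form $I=[sT,(s+\delta)T]\subset[0,\tau T]$, with $s$ and $\delta>0$ independent of $\lambda$.

Let $\mathcal Z=\Z\times\T$, with the product of counting measure and normalized measure. To $z=(x,\kappa)\in\mathcal Z$ we attach the velocity $v=-\omega'(\kappa)$ and the line $x(t)=x+vt$. The point $\bar z=(x,-\kappa)$ has the same line. Set
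\[
d(z,z')=|v-v'|+|x-x'|/T .
\]
Choose a real even $\varphi\in C_c^\infty(-1,1)$ such that $\varphi_\lambda=\lambda^{-1/2}\varphi(\cdot/\lambda)$ has norm one in $L^2(\T)$. The wave packets $u_z(k)=\varphi_\lambda(k-\kappa)\e^{-\ci kx}$ define an isometry $\psi\mapsto\mean{u_z,\psi}$ of $\hh$ into $L^2(\mathcal Z;\C^2)$. We identify $\hh$ with its image, and $\F$ with a subspace of the corresponding larger Fock space. The projection $\Pi$ onto $\hh$ has the kernel $\mean{u_z,u_{z'}}$, and
\begin{equation}\label{eq:repro}
|\mean{u_z,u_{z'}}|\le C\,\ind(|\kappa-\kappa'|\le2\lambda)\,\mean{\lambda(x-x')}^{-2}.
\end{equation}

\subsection{The emission amplitude}

With $b=v'-v$, define
\[
\theta_I(z,z')=\frac{\lambda g(\kappa)}{|b|}\,\ind\big(x(t)=x'(t)\text{ for some }t\in I\big)\,\ind\big(\lambda\Lambda^{10}\le|b|\le\Lambda^{-1},\ \sin\kappa'>\lambda\Lambda\big).
\]
It depends on $z$ only through its line. On its support, $d(z,z')\le(1+\tau)|b|$. Let $\theta_I^{>D}$ be its restriction to $|b|>D$, and let $\mathsf l(D)=\min(1,\Lambda^{-1}\ln_+D^{-1})$. In the next lemma, norms and scalar products are taken in the variable $z'$.

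\begin{lemma}\label{lem:theta}
The following hold uniformly in $z,\tilde z$ and $D$.
\begin{enumerate}
\item[(a)] $\norm{\theta_I^{>D}(z)}^2=\delta\gamma(\kappa)\mathsf l(D)+o(1)$. In particular, the part with $D\Lambda^{-3}\le|b|\le D\Lambda^3$ has norm $o(1)$.
\item[(b)] If $d(z,\tilde z)\le D/\Lambda$, then $\norm{\theta_I^{>D}(z)-\theta_I^{>D}(\tilde z)}=o(1)$.
\item[(c)] $\mean{\theta_I(z),\theta_I(\tilde z)}=\delta\gamma(\kappa)\,\mathsf l(d(z,\tilde z))+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $\kappa'$, the support in $x'$ is an interval of length $|b|\delta T\gg1$. The squared norm therefore has the density $(1+o(1))\,\delta g(\kappa)^2/(\Lambda|b|)$ in $\kappa'\in(0,\pi)$. The set $\{|b|\le D\}$ has measure at most $CD/|\sin\kappa|$, and $|g(\kappa)|\le C\sin^2\kappa$. Thus $\norm{\theta_I(z)}^2\le C\delta|\sin\kappa|^3$, and we may assume that $|\sin\kappa|$ is bounded below. Then $|\dd b/\dd\kappa'|=|\sin\kappa|+o(1)$, and integration gives (a).

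In (b), passing from $z$ to $\tilde z$ moves the ends of the $x'$-interval by $O(T|b|/\Lambda)$. It changes $b$ by a factor $1+O(1/\Lambda)$, and $g$ by $o(1)$. The motion of the cutoffs in $b$ is covered by (a).

For (c), let $d=d(z,\tilde z)$. By (a), we may discard $d/\Lambda\le|b|\le d\Lambda$. The part of either function with $|b|<d/\Lambda$ has support disjoint from what remains of the other function. For the parts with $|b|>d\Lambda$, use (a) and (b).
\end{proof}

\subsection{Rewriting the collision operator}

Name the flavour basis $f_\sigma=e_\sigma$ when $\sin\kappa>0$, and $\bar f_\sigma=e_{-\sigma}$ when $\sin\kappa<0$. A matrix $X\in\mathfrak{gl}(2)$ acts by $\mathsf J(X)=X$ in the first case and by $\mathsf J(X)=-X^{\rm t}$ in the second. We call these representations $\mathbf2$ and $\bar{\mathbf2}$. Define
\begin{equation}\label{eq:T}
\mathsf Tf_\sigma=\sum_a(f_a\otimes f_\sigma-f_\sigma\otimes f_a)\otimes\bar f_a,\qquad
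\mathsf T\bar f_\sigma=\sum_a(\bar f_\sigma\otimes f_a\otimes\bar f_a-\bar f_a\otimes f_a\otimes\bar f_\sigma).
\end{equation}
Only $a=-\sigma$ contributes. We use two properties of $\mathsf T$. First, it intertwines the actions of $\mathfrak{gl}(2)$, because $\sum_af_a\otimes\bar f_a$ is invariant. Second, it acts on the first factor through $\mathsf J$: with the matrix units $\mathsf E_{ab}$, both formulae read
\begin{equation}\label{eq:TJ}
\mathsf T=\sum_{a,b}\mathsf J(X_{ab})\otimes f_a\otimes\bar f_b,\qquad X_{ab}=\mathsf E_{ba}-\delta_{ab}1 .
\end{equation}

Set $\varpi(z',z'')=\mean{u_{z''},u_{\bar z'}}\,\ind(d(z',z'')\le\lambda\Lambda^2)$ and
\[
(\hb_I\psi)(z,z',z'')=\ci\,\theta_I(z,z')\,\varpi(z',z'')\,\mathsf T\psi(z).
\]
Let $\hA_I$ be the monomial with this kernel. On $n$ particles at $\mathbf z=(z_1,\dots,z_n)$, it is $\sqrt{(n+1)(n+2)}$ times the antisymmetrization of
\begin{equation}\label{eq:L}
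(\mathsf L_I\Psi)(\mathbf z,z',z'')=\ci\,\varpi(z',z'')\sum_{i=1}^n\theta_I(z_i,z')\,\mathsf T_i\Psi(\mathbf z).
\end{equation}
This operator adds a pair and does not move the old particles. Since $\int|\varpi|^2\dd z''\le1$, changing the amplitudes in \eqref{eq:L} by any functions $\vartheta_i(\mathbf z,z')$ changes $\mathsf L_I$ in norm by at most
\begin{equation}\label{eq:change}
C\sum_i\sup_{\mathbf z}\norm{\vartheta_i(\mathbf z,\cdot)} .
\end{equation}

\begin{proposition}\label{prop:eik}
In the norm $\norm\cdot_n$, we have $A_I=\hA_I-\hA_I^*+o(1)$. On $\hh$, we have $\hA_I^*\hA_I=2\delta\gamma+o(1)$.
\end{proposition}
\begin{proof}
\emph{Reduction of the true kernel.} The kernel of $A_I^+$ is that of $B_+$ times $\lambda\chi_I(\Omega)$. By momentum conservation, its operator norm is the supremum over $k$ of an $L^2$ norm in $(k_1,k_2)$. By \eqref{eq:product}, the critical points of $\Omega$ on $\{\Omega=0\}$ are the permutations of $(k,k,-k)$. Outside their $\mu$-neighbourhoods, $\{|\Omega|\le\eta\}$ has measure $O_\mu(\eta)$. That region thus has squared norm $O_\mu(\lambda^2T)=o(1)$.

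If $|\sin k|\le\mu_0$, then $|w|\le C(\mu+\mu_0)m$ inside the neighbourhoods, and \eqref{eq:dos3} makes their contribution small. The amplitude $\theta_I$ is also small for such momenta. We will send $\mu$, and then $\mu_0$, to zero after $\lambda$. We may therefore assume $|\sin k|\ge\mu_0\gg\mu$, and replace $w$ by its values at the critical points.

These values are $0$ at $(k,k,-k)$, $g(k)$ at $(k,-k,k)$, and $-g(k)$ at $(-k,k,k)$. The last two points contribute equally, by antisymmetry. Hence $A_I^+e_\sigma(k)$ reduces to
\begin{equation}\label{eq:saddle}
\ci\lambda g(k)\int_{|q|,|q'|\le\mu}\dd q\,\dd q'\,\chi_I(\Omega)\;e_\sigma(k-q)\wedge e_\sigma(-k+q+q')\wedge e_{-\sigma}(k-q'),
\end{equation}
where $|\Omega|\asymp|qq'|$. For $|q|<|q'|$, regard the first factor as the continuing particle and the other two as the emitted pair. For $|q'|<|q|$, regard the third factor as continuing. Reorder the factors so that the continuing particle comes first and the pair member with momentum in $(0,\pi)$ comes second. The two regions then have the same scalar kernel, and their flavours and signs are the two terms of \eqref{eq:T}.

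It remains to study this scalar kernel on $|q|<|q'|$. Each dyadic range of $|q'|$ has squared norm $O(1/\Lambda)$, and the region $|q'|\le\lambda$ has squared norm $O(\lambda^4T^2)=o(1)$. For fixed $L$, up to squared norm $O(1/L)+o(1)$, we may thus restrict to
\[
\mathcal D=\big\{\lambda\Lambda^{11}\le|q'|\le\Lambda^{-2},\ |qq'|\le L/T\big\}.
\]
This set has measure $O(L\Lambda/T)$, and $|q|\le L\lambda\Lambda^{-10}$ on it. Write the momenta of the pair as $(p,q-p)$ with $p\in(0,\pi)$, and let $b=\omega'(k)-\omega'(p)$. Then $\Omega=-qb+O(q^2)$, so on $\mathcal D$ the scalar kernel is
\begin{equation}\label{eq:scalar}
\ci\lambda g(k)\int_I\e^{\ci tqb}\,\dd t+o(\lambda T).
\end{equation}
The error has norm $o(1)$ on $\mathcal D$. By Plancherel in $q$, the main term has squared norm $\delta\gamma(k)+O(1/L)+o(1)$ there. The three factors in \eqref{eq:saddle} differ in flavour or in the sign of the momentum. Adding the two regions, we find $(A_I^+)^*A_I^+=2\delta\gamma+o(1)$ on $\hh$.

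\emph{Comparison with $\hb_I$.} By \eqref{eq:repro}, removing the cutoff from $\varpi$ costs $o(1)$. The scalar kernel of $\Pi^{\otimes3}\hb_I\Pi$ from $k$ to $(k-q,p,q-p)$ is then
\[
\ci\int\dd\kappa\,\dd\kappa'\,\varphi_\lambda(k-\kappa)\varphi_\lambda(k-q-\kappa)\varphi_\lambda(p-\kappa')\varphi_\lambda(p-q-\kappa')\sum_y\e^{-\ci qy}\,\theta_I\big((0,\kappa),(y,\kappa')\big).
\]
The sum is a Riemann sum over $y\in-(v'-v)I$, where $v'-v=b+O(\lambda)$. Since $|q|\ll\lambda$ and $T\lambda|q|\to0$, this kernel also equals \eqref{eq:scalar} on $\mathcal D$.

By Lemma \ref{lem:theta}(a), the scalar part of $\hb_I\psi$ has total squared norm $\delta\mean{\psi,\gamma\psi}+o(1)$ for unit $\psi\in\hh$. This is exhausted, up to $O(1/L)+o(1)$, by its projection under $\Pi^{\otimes3}$ restricted to $\mathcal D$. Everything else is therefore small. Letting $L\to\infty$ gives $A_I^+=\hA_I+o(1)$ on $\F_n$.

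\emph{The adjoint.} Lemma \ref{lem:theta}(b) with $D=\lambda\Lambda^9$, the bound \eqref{eq:repro} and the Schur test give $(\Pi\otimes1\otimes1)\hb_I-\hb_I\Pi=o(1)$. The jumps of $\mathsf T$ at $\sin\kappa=0$ are harmless, since $\theta_I$ is $o(1)$ there. So $\hA_I^*$ maps $\F_n$ into $\F$ up to $o(1)$, and hence $\hA_I^*=(A_I^+)^*+o(1)$ on $\F_n$. Finally, \eqref{eq:Abound} gives $A_I^0=o(1)$ and $A_I^-=-(A_I^+)^*+o(1)$.
\end{proof}

\section{Outgoing and balanced states}\label{sec:states}

A \emph{state} is a bounded family $\Psi=(\Psi_\lambda)$ in the larger Fock space, with particle number bounded independently of $\lambda$. We define two classes of states. Each is a linear space, is preserved by functions of $\N$, contains all one-particle states, and is closed under limits in the seminorm $\limsup_\lambda\norm{\Psi_\lambda}$.

\subsection{Emitted pairs do not return}

\begin{definition}
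Two particles $i\ne j$ are \emph{partners} if $d(z_i,z_j)\le\lambda\Lambda^2$. A configuration is $(s,\zeta)$-\emph{separated} if each particle has at most one partner, and any two particles which are not partners satisfy
\[
|x_i(t)-x_j(t)|\ge\zeta\,T\,d(z_i,z_j)\qquad\text{for all }t\in[sT,(\tau+1)T].
\]
A state $\Psi$ is \emph{outgoing at $s$} if, for every $s'>s$,
\[
\lim_{\zeta\to0}\limsup_{\lambda\to0}\norm{\ind(\text{not $(s',\zeta)$-separated})\,\Psi}=0 .
\]
\end{definition}

\begin{lemma}\label{lem:out}
Let $\Psi$ be outgoing at $s$.
\begin{enumerate}
\item[(a)] If $I\subset[0,sT]$, then $\hA_I\Psi$ and $\hA_I^*\Psi$ are outgoing at $s$.
\item[(b)] If $I\subset[sT,\tau T]$, then $\hA_I^*\Psi=o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $s'>s$. Up to an arbitrarily small error, $\Psi$ is supported on $(s',\zeta)$-separated configurations.

(a) The operator $\hA_I^*$ only removes particles, which preserves separation. For $\hA_I$, consider the $i$th term of \eqref{eq:L}, and write $d_{ij}=d(z_i,z_j)$. By \eqref{eq:change} and Lemma \ref{lem:theta}(a), we may assume that $|b|\notin[d_{ij}/\Lambda,d_{ij}\Lambda]$ for every $j$. The line of $z'$ meets that of $z_i$ no later than $sT$. Hence
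\[
|x'(t)-x_i(t)|\ge(s'-s)T|b|\quad\text{for }t\ge s'T,\qquad |b|\le d(z',z_i)\le(1+\tau)|b| .
\]
If $d_{ij}<|b|/\Lambda$, the same bounds hold for $z'$ and $z_j$, up to factors $1+o(1)$. If $d_{ij}>|b|\Lambda$, then $i$ and $j$ are not partners, and $z'$ inherits from $z_i$ its separation from $z_j$. The same applies to $z''$, since $d(z',z'')\le|b|\Lambda^{-8}$. So the two new particles are partners only of each other, and the new configuration is $(s',\zeta')$-separated for a fixed $\zeta'>0$.

(b) Removing $[sT,s'T]$ from $I$ changes $\hA_I^*$ by $O_n((s'-s)^{1/2})$. The remaining operator vanishes unless two particles which are not partners meet after time $s'T$. Separation excludes this. Now let $s'\to s$.
\end{proof}

\subsection{The emission rate is linear in the particle number}

For $D\in[\lambda\Lambda^3,\Lambda^{-1}]$, place a square grid of mesh $D$ in the plane of $(x/T,v)$, with a uniformly random offset. It divides $\mathcal Z$ into boxes. Given a configuration and a box $Q$, the sum $\mathsf J_Q=\sum_{z_i\in Q}\mathsf J_i$ is a representation of $\mathfrak{gl}(2)$ on the flavour space $(\C^2)^{\otimes n}$. Call an irreducible representation \emph{small} if it occurs in $\mathbf2$, $\bar{\mathbf2}$ or $\mathbf2\otimes\bar{\mathbf2}$.

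Let $\mathcal V$ be the closed subspace of those $\Psi$ for which $\Psi(\mathbf z)$ lies in the sum of the small isotypic components of $\mathsf J_Q$, for almost every $\mathbf z$ and every $Q$. On $\mathcal V$, however many particles the box contains,
\begin{equation}\label{eq:small}
|\mathsf J_Q(X)\Psi(\mathbf z)|\le2\norm X\,|\Psi(\mathbf z)| .
\end{equation}

\begin{definition}
A state is \emph{balanced} if $\sup_D\mathbb E\operatorname{dist}(\Psi,\mathcal V)^2\to0$, where $\mathbb E$ averages over the offset.
\end{definition}

\begin{lemma}\label{lem:bal}
If $\Psi$ is balanced, then so are $\hA_I\Psi$ and $\hA_I^*\Psi$.
\end{lemma}
\begin{proof}
Fix $D$. We modify \eqref{eq:L} in three steps.

First, discard $D/\Lambda\le|b|\le D\Lambda^2$. By Lemma \ref{lem:theta}(a), this costs $o(1)$ in norm. There remain a slow part, with $|b|<D/\Lambda$, and a fast part, with $|b|>D\Lambda^2$.

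Second, require $z'$ and $z''$ to lie in the same box. In the slow part, require also that the emitter $z_i$ lie in that box. This changes the kernel only where two of the $n+2$ particles are within distance $CD/\Lambda$ and in different boxes. For each configuration, that event has probability $O_n(1/\Lambda)$. Neither $\Psi$ nor the terms being cut off depend on the offset. The effect on $\hA_I\Psi$ and on $\hA_I^*\Psi$ is therefore $o(1)$ in mean square.

Third, in the fast part replace $\theta_I^{>D\Lambda^2}(z_i,z')$ by $\theta_I^{>D\Lambda^2}(z_Q,z')$, where $z_Q$ is a fixed point of the box $Q$ containing $z_i$. This costs $o(1)$, by Lemma \ref{lem:theta}(b). Require further that the box of the new pair contain no old particle $z_j$. If it did, then $|b|$ would be within a factor $2$ of $|v_j-v_i|$. By \eqref{eq:change} and Lemma \ref{lem:theta}(a), this too costs $o(1)$.

The modified operator and its adjoint preserve $\mathcal V$ exactly. Indeed, the slow part intertwines every $\mathsf J_Q$, since $\mathsf T$ is an intertwiner and all particles involved lie in one box. In the fast part, \eqref{eq:TJ} shows that the sum over the emitters in $Q$ acts on the old particles by the operators $\mathsf J_Q(X_{ab})$. These and their adjoints preserve the isotypic components of every box. The pair is created in, or removed from, a box of its own, where it carries $\mathbf2\otimes\bar{\mathbf2}$. The modified operator is bounded and all errors are uniform in $D$, so the lemma follows.
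\end{proof}

\begin{proposition}\label{prop:linear}
Let $\Psi$ be an $n$-particle state which is balanced and outgoing at $s$. If $I=[sT,(s+\delta)T]$, then
\[
\norm{\hA_I\Psi}^2\le Cn\delta\norm\Psi^2+o(1),
\]
where $C$ depends only on $V$ and $\beta$.
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:four}
\norm{\hA_I\Psi}^2\le4\norm{\mathsf L_I\Psi}^2+o(1).
\end{equation}
As in Lemma \ref{lem:out}, we may shorten $I$ slightly and assume that, on the support of $\Psi$, only partners meet during $I$. By Lemma \ref{lem:out}(a), we need only consider final configurations in which each particle has at most one partner.

The function $\hA_I\Psi$ is $((n+1)(n+2))^{-1/2}$ times a signed sum of copies of $\mathsf L_I\Psi$, one for each ordered choice of the new pair. Suppose that one copy is nonzero at a given configuration. Then two particles which are not partners meet during $I$. In any nonzero copy, the new pair must consist of one of these two particles and its partner. So at most four copies are nonzero there, and Cauchy--Schwarz gives \eqref{eq:four}.

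Next, by \eqref{eq:TJ} and \eqref{eq:L},
\[
\norm{\mathsf L_I\Psi}^2\le\sum_{a,b}\int\dd\mathbf z\sum_{i,j}\mean{\theta_I(z_i),\theta_I(z_j)}\,\mean{\mathsf J_i(X_{ab})\Psi(\mathbf z),\mathsf J_j(X_{ab})\Psi(\mathbf z)} .
\]
Let now $D$ be random as well, with $\ln D$ uniform on its range. Two points lie in the same box with probability $\mathsf l(d(z_i,z_j))+o(1)$, and $\gamma$ varies by $o(1)$ on a box. Lemma \ref{lem:theta}(c) therefore gives
\[
\mean{\theta_I(z_i),\theta_I(z_j)}=\delta\,\mathbb E\sum_Q\gamma_Q\,\ind(z_i,z_j\in Q)+o(1),
\]
where $\gamma_Q$ is the value of $\gamma$ at $z_Q$. Hence
\[
\norm{\mathsf L_I\Psi}^2\le\delta\sum_{a,b}\mathbb E\int\dd\mathbf z\sum_Q\gamma_Q\,|\mathsf J_Q(X_{ab})\Psi(\mathbf z)|^2+o(1).
\]
Since $\Psi$ is balanced, we may replace it here by its projection onto $\mathcal V$. At most $n$ boxes are occupied, and \eqref{eq:small} finishes the proof.
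\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Call a state in $\F$ \emph{admissible at $s$} if it is balanced and outgoing at $s$.

\begin{lemma}\label{lem:step}
Let $\Phi,\Psi$ be admissible at $s$, and let $I=[sT,(s+\delta)T]$. Then $Y_I\Psi$ is admissible at $s+\delta$, we have $A_I\Psi=\hA_I\Psi+o(1)$, and
\begin{equation}\label{eq:step}
\mean{\Phi,(Y_I-1)\Psi}=-\tfrac12\mean{\hA_I\Phi,\hA_I\Psi}+o(1).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:chen} and \eqref{eq:Zbound}, $Z_I$ is a finite sum of commutators $[A_{J'},A_J]$, with $J'$ following $J$ inside $I$, up to an error $c_n2^{-r/4}\delta+o(1)$. Here $r$ is arbitrary. By Proposition \ref{prop:eik}, $Y_I$ is thus approximated arbitrarily well by polynomials in the operators $\hA_J$ and $\hA_J^*$ with $J\subset I$. Lemmas \ref{lem:out}(a) and \ref{lem:bal} give the first claim.

By Lemma \ref{lem:out}(b), $\hA_J^*\Phi$ and $\hA_J^*\Psi$ are $o(1)$ for $J\subset I$. This gives the second claim. It also gives $\mean{\Phi,A_I\Psi}=o(1)$ and
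\[
\mean{\Phi,A_JA_{J'}\Psi}=-\mean{\hA_J\Phi,\hA_{J'}\Psi}+o(1).
\]
If $J$ follows $J'$, then $\hA_{J'}\Psi$ is outgoing at the start of $J$, so the right side is $o(1)$. The opposite order is symmetric. Hence $Z_I$ does not contribute to \eqref{eq:step}, and $\frac12(A_I)^2$ gives the stated term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\phi,\psi$ be arbitrary families of unit vectors in $\hh$. Take a large integer $M$, and put $\delta=\tau/M$ and $I_j=[(j-1)\delta T,j\delta T]$. Let $n=\lfloor\delta^{-\varkappa}\rfloor$, where $\varkappa>0$ is so small that the constants below satisfy $c_n\le C\delta^{-1/4}$. We let $\lambda\to0$ at fixed $M$. Define
\[
\Psi_0=\psi,\qquad \Psi_j=\ind(\N\le n)\,Y_{I_j}\Psi_{j-1}.
\]
By Lemma \ref{lem:step}, $\Psi_j$ is admissible at $j\delta$.

\emph{Moments.} Fix an integer $a\ge1$, and abbreviate $\Psi=\Psi_{j-1}$, $Y=Y_{I_j}$, $\hA=\hA_{I_j}$. By \eqref{eq:step} with $\Phi=\N^a\Psi$,
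\[
2\operatorname{Re}\mean{\N^a\Psi,(Y-1)\Psi}=-\mean{\hA\Psi,(\N-2)^a\hA\Psi}+o(1).
\]
By Proposition \ref{prop:two} and Lemma \ref{lem:step},
\[
\norm{\N^{a/2}(Y-1)\Psi}^2\le\mean{\hA\Psi,\N^a\hA\Psi}+C_ac_n\delta^{3/2}\norm{\N^{a/2}\Psi}^2+o(1).
\]
Add these relations and apply Proposition \ref{prop:linear} in each sector. Since $l\big((l+2)^a-l^a\big)\le C_al^a$, we obtain
\[
\norm{\N^{a/2}Y\Psi}^2\le(1+C_a\delta)\norm{\N^{a/2}\Psi}^2+o(1).
\]
Iteration gives, with $C_a$ independent of $M$,
\begin{equation}\label{eq:moments}
\norm{\N^{a/2}Y_{I_j}\Psi_{j-1}}^2\le\e^{C_a\tau}+o(1),\qquad 1\le j\le M.
\end{equation}

\emph{Comparison with the true dynamics.} Proposition \ref{prop:sew}, Proposition \ref{prop:hier}(b) and \eqref{eq:moments} give
\[
\norm{U_{\delta T}S\e^{(j-1)\delta T\Lo}\Psi_{j-1}-S\e^{j\delta T\Lo}\Psi_j}\le\e^{C_a\tau}\big(c_n\delta^{3/2}+n^{-a/2}\big)+o(1).
\]
Choose $a\ge3/\varkappa$. The right side is then at most $C_\tau\delta^{5/4}+o(1)$. Summing over $j$ and using unitarity,
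\begin{equation}\label{eq:compare}
\norm{U_{\tau T}S\psi-S\e^{\tau T\Lo}\Psi_M}\le C_\tau\delta^{1/4}+o(1).
\end{equation}

\emph{The one-particle component.} Apply \eqref{eq:step} with an arbitrary one-particle state $\Phi$, and use the last claim of Proposition \ref{prop:eik}. It follows that each step multiplies the one-particle component by $1-\delta\gamma$, up to $o(1)$. The one-particle component of $\Psi_M$ is therefore $(1-\tau\gamma/M)^M\psi+o(1)$. Insert this in \eqref{eq:compare}, use Proposition \ref{prop:hier}(b), and let $M\to\infty$. We obtain
\[
\mean{S\phi,U_{\tau T}S\psi}-\mean{\phi,\e^{\ci\tau T\omega-\tau\gamma}\psi}\longrightarrow0 .
\]
Since the families were arbitrary, this is convergence in operator norm. By translation and gauge invariance, both forms are given by Fourier multipliers, so their difference tends to zero in $L^\infty(\T)$.

Take the flavour $\sigma=-$ and $k=\frac\pi2-p$. Then $\nu(k)=W(p)$, $\omega(k)=-\varepsilon_\lambda(p)$ and $\gamma(k)=\Gamma(p)$. So at $t=\tau T$, the Fourier transform of $\rho(a_0^*a_x(t))$ is $W(p)\e^{-\ci\varepsilon_\lambda(p)t-\Gamma(p)\tau}+o(1)$. The flavour $\sigma=+$ at $k=p-\frac\pi2$ gives, after complex conjugation, the same for $\rho(a_x(t)a_0^*)$, with $1-W(p)$ in place of $W(p)$. Add the two. As $G_\lambda$ is continuous in $p$, this proves the claim for fixed $\tau>0$.

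Propositions \ref{prop:two} and \ref{prop:sew} give $\norm{U_hS-S\e^{h\Lo}}_1\le C(h/T)^{1/2}+o(1)$, uniformly in $h\le T$. The convergence is therefore uniform on $[0,\tau_0]$. Negative times follow from $G_\lambda(p,-t)=\overline{G_\lambda(p,t)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By stationarity, $G_\lambda(p,\cdot)$ is positive definite, and $G_\lambda(p,0)=1$. The first claim follows from L\'evy's continuity theorem. For $t=s_0\lambda^{-2}=s_0\Lambda T$,
\[
\frac1t\int_0^t|G_\lambda(p,t')|^2\dd t'\le\iint\min\Big(1,\frac2{s_0\Lambda\,T|E-E'|}\Big)\,\mu_{\lambda,p}(\dd E)\mu_{\lambda,p}(\dd E').
\]
This tends to zero, because the Lorentzian has no atoms.
\end{proof}

\appendix
\section{Appendix}

\subsection{Derivation of the hierarchy for Wick polynomials}\label{app:hier}

Write $u=(x,\sigma)$ and $\bar u=(x,-\sigma)$. Let $\kappa_j(u_1,\dots,u_j)$ be the antisymmetrized truncated expectations of the fields $\xi_u$ in the state $\rho$, and let $\kappa_j^0$ be their values at $\lambda=0$. They vanish for odd $j$, and $\kappa_j^0=0$ for $j>2$.

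We use the $\ell^1$-clustering of weakly interacting fermions at positive temperature, due to Salmhofer \cite{Sa}: there are $\lambda_0,C>0$, depending on $V$ and $\beta$, such that
\begin{equation}\label{eq:cluster}
\sup_{u_1}\sum_{u_2,\dots,u_j}|\kappa_j-\kappa_j^0|\le\lambda(Cj)^{Cj},\qquad j\ge2,\quad 0<\lambda\le\lambda_0 .
\end{equation}
It is stated, with the sharper constant $C^jj!$, as condition (L1) in \cite{MNST}. For $\beta=0$ the left side vanishes. The function $\kappa_2^0$ is summable, since $\nu$ is analytic.

\begin{proof}[Proof of Proposition \ref{prop:hier}]
Identify polynomials in the fields with elements of the exterior algebra, by means of antisymmetrized products. Let $\alpha_u^*,\alpha_u$ be the creation and annihilation operators of that algebra. Left multiplication by $\xi_u$ is $\alpha_u^*+\frac12\alpha_{\bar u}$, and graded right multiplication is $\alpha_u^*-\frac12\alpha_{\bar u}$. Hence $\mathcal L=\ci[H,\cdot\,]$ is the sum of the one-particle operator $\ci\sin k$ and
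\begin{equation}\label{eq:liou}
\lambda\sum\mathsf v(u_1,\dots,u_4)\Big(\alpha_{u_1}^*\alpha_{u_2}^*\alpha_{u_3}^*\alpha_{\bar u_4}+\frac14\,\alpha_{u_1}^*\alpha_{\bar u_2}\alpha_{\bar u_3}\alpha_{\bar u_4}\Big).
\end{equation}
Here $\mathsf v$ is totally antisymmetric, translation invariant and of finite range. The first monomial sends $\xi_{x,\sigma}$ to $\ci\sigma\lambda\sum_yV(x-y)\,\xi_{x,\sigma}\wedge\xi_{y,+}\wedge\xi_{y,-}$. Its Fourier transform is the formula in (d) without the factors $\nu$. Since $\hV$ is even and smooth, every Fourier component of $\mathsf v$ is $O(m^2)$.

The state is $\rho(X)=\mean{1,\e^{\mathcal K}X}$, where $\mathcal K=\sum_j\frac1{j!}\sum\kappa_j(u_1,\dots,u_j)\,\alpha_{u_j}\cdots\alpha_{u_1}$. The Wick ordering is $S_0=\e^{-\mathcal K}$, which is a finite sum on each local polynomial. The moment--cumulant formula expresses $\rho((S_0X)^*S_0X')$ as a sum over partitions of the fields in which every block meets both $X$ and $X'$. A block of size two carries the ordered two-point function. By the Schur test and \eqref{eq:cluster}, each block is a bounded operator. It equals the multiplier $\nu$ plus $O(\lambda)$ if it has size two, and it is $O(\lambda(Cj)^{Cj})$ if it has size $j>2$. Define $S$ by multiplying each particle by $\nu^{-1/2}$ and then applying $S_0$. There are at most $(Cn)^{Cn}$ partitions, so the second bound in (b) follows.

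To compute $S_0^{-1}\mathcal LS_0$, replace each $\alpha_u^*$ by $\alpha_u^*+[\mathcal K,\alpha_u^*]$ and normal order. The terms without a creation operator add up to zero, since $\mean{1,S_0^{-1}\mathcal LS_0X}=\rho(\mathcal LS_0X)=0$ by stationarity. Apart from the free term, each remaining term consists of one vertex $\lambda\mathsf v$ connected to at most two cumulants. It has at least one creation and one annihilation operator, so the Schur test bounds its kernel.

We put into $\lambda^2\mathcal R$ all terms which contain a factor $\kappa_j-\kappa_j^0$. On $\F_n$, only terms with at most $n$ annihilation operators act. Thus \eqref{eq:cluster} gives the first bound in (b).

The other terms contain only $\kappa_2^0$. Up to a common sign, this is the odd Fourier multiplier $\nu-\frac12$, for both flavours. Contracting two legs of the vertex gives the Hartree--Fock correction in \eqref{eq:HF}, which completes $\Lo$. The first monomial of \eqref{eq:liou}, with no replacement, is $B_+$. Two replacements in it, together with the second monomial, give $B_-$, whose kernel is $\mathsf v$ times a smooth function.

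One replacement gives $B_0$. By the antisymmetry of $\mathsf v$, its kernel contains the factor $\nu(k)+\nu(l)-1$, where $k,l$ are the annihilated momenta. This vanishes for $k+l=0$. The conjugation by $\nu^{1/2}$ preserves all these properties and produces the square root in (d).

We have proved (a) on local polynomials. Its integrated form extends to $\F_n$ by continuity, since all the operators are bounded there.
\end{proof}

\subsection{Proof of the density estimates}\label{app:dos}

\begin{proof}[Proof of Lemma \ref{lem:dos}]
The bound \eqref{eq:dos2} follows from Lemma \ref{lem:sum} with $f=1$. For \eqref{eq:dos3}, we may assume $\eta\le1$ and absorb $\omega(K)$ into $E$. Fix $P=k_1+k_2$ and apply Lemma \ref{lem:sum} with $f=m^2$. For $\pm y\ge0$ we have $|F(y)|\le|F(\pm1)|+C(1\mp y)$. The second term contributes $C\eta/(|P|+\eta)$, whose integral is $O(\eta\Lambda)$. The two edges together contribute at most
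\begin{equation}\label{eq:edge}
C\eta\int_\T\frac{m(u,u,u')^2\,\dd u}{(|\sin u|+\eta)^{1/2}\,(|\Theta(u)-E|+\eta)^{1/2}},\qquad u'=K-2u,\quad\Theta(u)=2\omega(u)+\omega(u').
\end{equation}
The function $\Theta$ is a nonconstant trigonometric polynomial of bounded degree. Put $\Delta=|\cos u-\cos u'|$. By \eqref{eq:omega}, $|\Theta'|\ge\Delta$ and $\omega''(k)=-(1+O(\lambda))\sin k$. We also have
\[
|\sin^2u-\sin^2u'|\le2\Delta,\qquad m(u,u,u')^2=\sin^2u+1-\cos(u+u')\le3\sin^2u+2\Delta .
\]

Where $\Delta\ge\frac18\sin^2u$, we have $m^4\le C|\Theta'|$. By Cauchy--Schwarz, this part of the integral in \eqref{eq:edge} is at most
\[
C\Big(\int\frac{\dd u}{|\sin u|+\eta}\Big)^{1/2}\Big(\int\frac{|\Theta'|\,\dd u}{|\Theta-E|+\eta}\Big)^{1/2}\le C\Lambda .
\]

Where $\Delta<\frac18\sin^2u$, we have $m^2\le4\sin^2u$ and $\sin^2u'\ge\frac34\sin^2u$. Hence
\[
|\Theta''|=|2\omega''(u)+4\omega''(u')|\ge|\sin u| .
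\]
On the part where $\mu\le|\sin u|\le2\mu$, which is a bounded number of intervals, the set $\{|\Theta-E|\le y\}$ thus has measure at most $C\sqrt{y/\mu}$. Summing over dyadic $y\ge\eta$ bounds this part of the integral by $C\mu^{3/2}\mu^{-1/2}\Lambda$. The sum over dyadic $\mu\le1$ is $O(\Lambda)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} I.~Bailleul and M.~Gubinelli. Unbounded rough drivers. \emph{Ann. Fac. Sci. Toulouse Math.} 26, 2017.
\bibitem{BCM} A.~Bassetto, M.~Ciafaloni, and G.~Marchesini. Jet structure and infrared sensitive quantities in perturbative QCD. \emph{Phys. Rep.} 100, 1983.
\bibitem{BR} O.~Bratteli and D.~W. Robinson. \emph{Operator Algebras and Quantum Statistical Mechanics 2}. Springer, 1997.
\bibitem{Da} A.~M. Davie. Differential equations driven by rough paths: an approach via discrete approximation. \emph{Appl. Math. Res. Express}, 2008.
\bibitem{DH} Y.~Deng and Z.~Hani. Full derivation of the wave kinetic equation. \emph{Invent. Math.} 233, 2023.
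\bibitem{GLC} B.~Gershgorin, Y.~V. Lvov, and D.~Cai. Interactions of renormalized waves in thermalized Fermi--Pasta--Ulam chains. arXiv:nlin/0703051, 2007.
\bibitem{Ka} T.~Kato. Wave operators and similarity for some non-selfadjoint operators. \emph{Math. Ann.} 162, 1966.
\bibitem{LM} J.~Lukkarinen and M.~Marcozzi. Wick polynomials and time-evolution of cumulants. \emph{J. Math. Phys.} 57, 2016.
\bibitem{LP} J.~Lukkarinen and S.~Pirnes. Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators. arXiv:2610.31374, 2026.
\bibitem{LPV} J.~Lukkarinen, S.~Pirnes, and A.~Vuoksenmaa. Finite lattice kinetic equations for bosons, fermions, and discrete NLS. arXiv:2601.10486, 2026.
\bibitem{LS09} J.~Lukkarinen and H.~Spohn. Not to normal order---notes on the kinetic limit for weakly interacting quantum fluids. \emph{J. Stat. Phys.} 134, 2009.
\bibitem{LS11} J.~Lukkarinen and H.~Spohn. Weakly nonlinear Schr\"odinger equation with random initial data. \emph{Invent. Math.} 183, 2011.
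\bibitem{MNST} P.~S. Madsen, P.~T. Nam, H.~Spohn, and M.-B. Tran. On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas. arXiv:2605.13499, 2026.
\bibitem{Sa} M.~Salmhofer. Clustering of fermionic truncated expectation values via functional integration. \emph{J. Stat. Phys.} 134, 2009.
\bibitem{VW} K.~D. Vassilev and B.~Wu. Rigorous derivation of the wave kinetic equation for full $\beta$-FPUT system. arXiv:2605.19308, 2026.
\bibitem{YLK} T.~Young, J.~Lloyd, and C.~von Keyserlingk. Breakdown of Fermi's golden rule in 1d systems at non-zero temperature. arXiv:2508.00254, 2025.
\end{thebibliography}

\end{document}
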